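\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{KeyLemma}{Key Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{ques}{Question}
\newenvironment{defin}{\medskip\noindent{\sc Definition}.}{\goodbreak\medskip}
\newenvironment{nota}{\medskip\noindent{\sc Notations}.}{\goodbreak\medskip}
\newenvironment{remk}{\medskip\noindent{\sc Remark}.}{\goodbreak\medskip}

\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Rc}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Amax}{\overline A}
\newcommand{\Amin}{\underline A}
\newcommand{\slope}{\operatorname{sl}}
\newcommand{\wt}[1]{\langle #1\rangle}

\begin{document}
\title{Twist maps with vanishing residues and no invariant curve}
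\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article rests on one realization statement.

\noindent\textsc{key lemma}: the residues of the minimizing periodic orbits of a $C^\infty$ twist map without essential invariant curves can be prescribed, provided that they are not polynomially small, or that they are only prescribed along the convergents of a uniform family of numbers of Roth type.

It has three consequences for Greene's residue criterion:
\begin{enumerate}
\item there is a $C^\infty$ symplectic twist map with no essential invariant curve whose minimizing periodic orbits have residues that tend to $0$ as the period tends to infinity. For this map the criterion predicts a curve at every irrational rotation number, and it is wrong at every one;
\item there is a $C^\infty$ symplectic twist map with no essential invariant curve for which these residues are exactly $0$ along all the convergents of the golden mean, and of all the numbers in a set of almost full measure;
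\item all the Aubry-Mather Cantor sets of the first map have zero Lyapunov exponents, so an instability zone need not contain a hyperbolic one.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

An exact symplectic twist map $f$ of the annulus $\A=\T\times\R$ has an Aubry-Mather set for every irrational rotation number $\rho$.\footnote{Definitions are in subsections \ref{ssnot} and \ref{ssAM}.} Whether this set lies on an invariant curve decides whether orbits can cross it. In 1979, J.~M.~Greene \cite{Gre} proposed to read the answer on nearby periodic orbits, and his method has become the standard numerical test for the breakup of invariant curves. One takes the convergents $p_n/q_n$ of $\rho$ and a periodic point $x_n$ with rotation number $p_n/q_n$, and computes the {\em residue} and the {\em mean residue}
$$R_n=\tfrac14\left(2-{\rm Tr}\,Df^{q_n}(x_n)\right),\qquad \Rc_n=|R_n|^{1/q_n}.$$
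Like M.-C.~Arnaud and P.~Berger in \cite{AB}, we take for $x_n$ a minimizing periodic point. The criterion is used in two forms, the second of which is the one studied by R.~S.~MacKay in \cite{Mac2}.

\medskip
\noindent\textsc{Residue criterion}. {\em An invariant curve with rotation number $\rho$ exists when $R_n\to0$ and does not exist when $|R_n|\to\infty$. In terms of mean residues, it exists when $\lim\Rc_n\le1$ and does not exist when $\lim\Rc_n>1$.}
\medskip

C.~Falcolini and R.~de la Llave \cite{FL} and MacKay \cite{Mac2} proved that the residues behave as predicted near a K.A.M.\ curve and near a uniformly hyperbolic Cantor set. Arnaud and Berger \cite{AB} proved that an irrational invariant curve of a $C^{1+\alpha}$ twist map has zero Lyapunov exponents. They deduced that $\limsup\Rc_n>1$ excludes a curve. The other half of the criterion, which passes from small residues to the existence of a curve, is the subject of this article.

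There are results in its favour. Far from integrability, the Aubry-Mather sets of the standard map are uniformly hyperbolic \cite{Gor}. P.~Le Calvez \cite{LeC} proved that for a generic twist map they are uniformly hyperbolic for an open and dense set of rotation numbers. There are also isolated exceptions. M.~Herman \cite{Her} built, in finite regularity, Aubry-Mather Cantor sets that lie on a $C^1$ curve but on no invariant curve, and such sets have zero exponents \cite{Arn}. The work closest to ours is that of L.~Wang \cite[Theorem 8]{Wan}. For each $\rho$ in a certain set of measure zero, Wang builds a $C^\infty$ map that has no invariant curve and whose Aubry-Mather set of rotation number $\rho$ has positive length. This set comes from an invariant curve by a perturbation in a gap. Its exponents therefore vanish by \cite{AB}, and the mean residue criterion fails at $\rho$.

In these examples the map is designed for one rotation number, and a zero exponent only says that the residues grow subexponentially. Two ways of saving the criterion remain.

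\begin{ques}\label{Q1}
Does the criterion hold, for each smooth twist map, at most rotation numbers, in the sense of measure or of category?
\end{ques}

\begin{ques}\label{Q2}
Does an invariant curve exist when the residues themselves tend to $0$, or when they all vanish?
\end{ques}

Both answers are negative. Our examples are generalized standard maps
$$f_\varphi(\theta,r)=(\theta+r+\varphi(\theta),\,r+\varphi(\theta)),\qquad \varphi\in C^\infty(\T),\quad \int_\T\varphi=0 .$$

\begin{thm}\label{thall}
Let $(\lambda_q)_{q\ge1}$ be a sequence in $(0,1]$ with $\log\lambda_q=o(\log q)$, for instance $\lambda_q=1/\log(q+2)$. There is a $C^\infty$ map $f_\varphi$ such that
\begin{enumerate}
\item $f_\varphi$ has no essential invariant curve;
\item for every rational number $p/q$, there is exactly one minimizing periodic orbit with rotation number $p/q$, and its residue is $-\lambda_q/4$;
\item for every irrational $\rho$, the minimizing measure with rotation number $\rho$ has zero Lyapunov exponents.
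\end{enumerate}
\end{thm}

When $\lambda_q\to0$, we get $R_n\to0$ and $\Rc_n\to1$ along every sequence of rationals with an irrational limit. Both forms of the criterion then fail at all irrational rotation numbers at once. If we give up a small set of rotation numbers, the residues can be made equal to those of the integrable map.

\begin{thm}\label{thzero}
Let $(N_q)_{q\ge1}$ be a sequence in $[1,\infty)$ with $\log N_q=o(\log q)$, and let
\begin{equation}\label{eqD}
\Dc=\left\{\rho\notin\mathbb Q\ ;\ \left|\rho-\frac pq\right|\ge\frac1{N_q\,q^2}\ \text{ for all } \frac pq\right\}.
\end{equation}
There is a $C^\infty$ map $f_\varphi$ with no essential invariant curve such that, for every $\rho\in\Dc$ and every convergent $p/q$ of $\rho$, all the minimizing periodic orbits with rotation number $p/q$ have residue $0$.
\end{thm}

The set $\Dc$ contains the golden mean as soon as $N_q\ge3$. It can be chosen to contain any given number of Roth type. For $N_q=C\log^2(q+1)$, its complement in $[0,1]$ has measure $O(1/C)$. In Theorem \ref{thzero} the mean residue is $0$, so a stricter threshold for $\Rc_n$ does not repair the criterion either.

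Both theorems are special cases of the following statement.

\begin{KeyLemma}
Let $\lambda_q\in[0,1]$ and $N_q\in[1,\infty]$ be such that $\omega_q=\min(N_q,1/\lambda_q)$ is finite and $\log\omega_q=o(\log q)$. Define $\Dc$ by \eqref{eqD}. There is a $C^\infty$ map $f_\varphi$ with no essential invariant curve such that, for every $\rho\in\Dc$:
\begin{enumerate}
\item[(a)] the minimizing measure with rotation number $\rho$ has zero Lyapunov exponents;
\item[(b)] if $p/q$ is a convergent of $\rho$, every minimizing periodic orbit with rotation number $p/q$ has residue $-\lambda_q/4$, and this orbit is unique if $\lambda_q>0$.
\end{enumerate}
\end{KeyLemma}

Theorem \ref{thall} also shows that the genericity assumption of Le Calvez cannot be removed. The slow convergence that Arnaud and Berger found at the boundary of an instability zone can occur at every Cantor set inside the zone.

\begin{cor}\label{cor}
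Let $f$ be a map given by Theorem \ref{thall}, let $\rho$ be irrational and let $K_\rho$ be the Aubry-Mather set with rotation number $\rho$. Then:
\begin{enumerate}
\item $K_\rho$ is not uniformly hyperbolic;
\item if $x\notin K_\rho$ and $d(f^nx,K_\rho)\to0$, then $e^{tn}d(f^nx,K_\rho)\to\infty$ for all $t>0$;
\item the mean residues of the minimax periodic orbits also satisfy $\limsup\Rc_n\le1$ when $p_n/q_n\to\rho$.
\end{enumerate}
\end{cor}

Here is the idea of the proof. A barrier confines the minimizing orbits to a short interval, where they are coded by Sturmian words. We group the letters into longer and longer blocks, following the continued fraction of the rotation number. The function $\varphi$ will be affine near every position that is interior to a block, so each block acts on its two ends as a linear spring. The main estimate says that different pairs of adjacent blocks exert clearly different forces on their common end. We can then give $\varphi$ the shape of a staircase, with one step for each pair. This sends different rotation numbers to disjoint intervals, on which $\varphi$ can be chosen independently. The spring constants decay faster than every power of the size of these intervals, which makes $\varphi$ smooth. They decay subexponentially in the length of the blocks, which makes the exponents vanish.

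Several ingredients are classical. The coding is that of the anti-integrable limit \cite{AA}. The elimination of sites along the continued fraction is the variational form of MacKay's renormalization \cite{Mac1}. The idea of acting on long orbits by a $C^\infty$-small change of the potential in one comparatively large interval goes back to J.~Mather \cite{Mat2}.

\begin{remk}
Our maps are far from integrable, and $\varphi$ is affine on some intervals. The method therefore says nothing about the standard map itself, or about other analytic maps. It also controls only the mean residues of the minimax orbits, and not their residues.
\end{remk}

We do not know whether the range of residues in Theorem \ref{thall} is optimal.

\begin{ques}
Suppose that the minimizing periodic orbits of a $C^\infty$ twist map have residues $O(q^{-c})$, for some $c>0$ and all $p/q$ in an interval. Is there an invariant curve with rotation number in this interval?
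\end{ques}

\subsection{Structure of the article}
Section \ref{s2} describes one step of the reduction and proves that the forces are separated. In section \ref{s3} we build $\varphi$ and prove that it is smooth. In section \ref{s4} we follow the minimizing orbits through the construction and prove the Key Lemma. Theorems \ref{thall} and \ref{thzero} and Corollary \ref{cor} are deduced in section \ref{s5}.

\subsection{Some notations and definitions}\label{ssnot}

\begin{nota}

\noindent$\bullet$ $\T=\R/\Z$, and fractions $p/q$ are always irreducible.

\noindent$\bullet$ The length of a finite word $w$ in the letters $0,1$ is $|w|$. Its {\em slope} $\slope(w)$ is the number of letters $1$ divided by $|w|$.

\noindent$\bullet$ $\wt k=2+|k|$ for $k\in\Z$.

\noindent$\bullet$ $\chi$ is a fixed smooth non-decreasing function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\noindent$\bullet$ $\Theta$ is a fixed smooth odd non-decreasing function, with $\Theta(t)=t$ on $[-\frac23,\frac23]$ and $\Theta=1$ on $[1,\infty)$.
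\end{nota}

The map $f_\varphi$ is an exact symplectic positive twist map. Its generating function is $S(\theta,\theta')=\frac12(\theta'-\theta)^2+V(\theta)$, where $V'=\varphi$. We identify an orbit $(\theta_j,r_j)$ of its lift with the sequence $(\theta_j)$. We have $r_j=\theta_j-\theta_{j-1}$ and
\begin{equation}\label{eqorbit}
\theta_{j-1}-2\theta_j+\theta_{j+1}=\varphi(\theta_j).
\end{equation}
In the same way, the orbits of $Df_\varphi$ are the {\em Jacobi fields}, that is, the solutions of $\xi_{j-1}-2\xi_j+\xi_{j+1}=\varphi'(\theta_j)\xi_j$.

\begin{defin}
An orbit is {\em minimizing} if each of its finite segments minimizes $\sum S(\theta_j,\theta_{j+1})$ with fixed ends. It is {\em periodic with rotation number $p/q$} if $\theta_{j+q}=\theta_j+p$ for all $j$. A simple closed curve in $\A$ is {\em essential} if it is not contractible.
\end{defin}

\subsection{Aubry-Mather theory}\label{ssAM}
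We use the following facts, for which we refer to \cite{Ban} and \cite{MF}.
\begin{enumerate}
\item[(AM1)] There are minimizing periodic orbits with every rational rotation number. For irrational $\rho$, the minimizing orbits with rotation number $\rho$ form a non-empty compact set $K_\rho\subset\A$, the {\em Aubry-Mather set}. It carries a unique invariant probability $\mu_\rho$, the {\em minimizing measure}. The invariant probabilities on minimizing periodic orbits converge to $\mu_\rho$ when $p/q\to\rho$.
\item[(AM2)] Let $(\theta_j)$ be a minimizing orbit with rotation number $\rho$, and assume that $\rho$ is irrational or that the orbit is periodic. Then $j\rho+p\mapsto\theta_j+p$ is a well-defined increasing map on $\rho\Z+\Z$.
\item[(AM3)] An essential invariant curve is a graph over $\T$, and all its orbits are minimizing.
\end{enumerate}
Varying a single $\theta_j$ shows that $\varphi'(\theta_j)\ge-2$ along a minimizing orbit. So, by (AM3), there is no essential invariant curve if $\varphi'<-2$ somewhere. This is Mather's criterion \cite{Mat1}.

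The maps $(\theta_j)\mapsto(\theta_j+j)$ and $(\theta_j)\mapsto(\theta_{-j})$ preserve minimizing orbits, residues and Lyapunov exponents. They change $\rho$ into $\rho+1$ and $-\rho$, and $\Dc$ is invariant under these changes. It is therefore enough to study rotation numbers in $[0,\frac12]$.

\section{On the forces exerted by long blocks}\label{s2}

Fix sequences as in the Key Lemma, and choose $\delta\in(0,10^{-6}]$ such that $\delta\,\omega_q\le q$ for all $q$. Constants $C$ may depend on these data, and constants $C_s$ may also depend on an integer $s$. They depend on nothing else. For a word $w$, we write $\lambda_w,N_w,\omega_w$ for the values of the sequences at $q=|w|$.

\subsection{Blocks and nodes}

\begin{defin}
A {\em block} is a word $w$ together with a scale $\eta_w\in(0,\delta/|w|]$, a point $c_w\in\R$, a number $A_w\in(0,1]$ and two affine functions $F_w,G_w$.
\end{defin}

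The last three data have the following meaning. Suppose that a piece of orbit $\theta_i,\dots,\theta_{i'}$ is coded by $w$, and that its ends have positions $x,x'$ modulo $\Z$. We will arrange that
\begin{equation}\label{eqspring}
\begin{aligned}
\theta_{i+1}-\theta_i&=F_w(x)+A_w(x'-x),\\
\theta_{i'-1}-\theta_{i'}&=G_w(x')+A_w(x-x').
\end{aligned}
\end{equation}

To a block $w$, with $\eta=\eta_w$, we associate the odd non-decreasing function
$$\Gamma_w(t)=\lambda_wt+\eta^{-4}\int_0^t\chi\left(\eta^{-6}(|t'|-\eta^2)\right)dt' .$$
Its slope is $\lambda_w$ on the {\em core} $\{|t|\le\eta^2\}$, and $\lambda_w+\eta^{-4}$ on the {\em walls} $\{|t|\ge\eta^2+\eta^6\}$. It satisfies
\begin{equation}\label{eqGamma}
\begin{aligned}
|\Gamma_w(t)|\le1&\ \Longrightarrow\ |t|\le\eta^2+3\eta^4,\\
|t|\le\eta^2+\eta^6&\ \Longrightarrow\ |2t+\Gamma_w(t)|\le5\eta^2 .
\end{aligned}
\end{equation}
By the choice of $\delta$ we have $\omega_w\le1/\eta_w$. In other words, $\lambda_w\ge\eta_w$ or $N_w\le1/\eta_w$.

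\begin{defin}
A {\em node} $\nu=(u,v)$ consists of two blocks, an interval $E$ of length $\ell\le\frac1{20}$ and two points $m,z$. We set
$$\eps=\min(\eta_u,\eta_v),\quad \Amax=\max(A_u,A_v),\quad\Amin=\min(A_u,A_v),$$
$$\kappa=\eps^{-10}\Amax,\qquad J=[m-\tfrac\eps2,m+\tfrac\eps2],$$
and we require:
\begin{enumerate}
\item[(N0)] $\eta_u,\eta_v\le6\eps$ and $\frac12\le|u|/|v|\le2$;
\item[(N1)] $[m-100\eps,z+100\eps]\subset E$ and, for $w\in\{u,v\}$,
$$m+100\eps\le c_w\le z-100\eps,\qquad|m+z-2c_w|\ge100\eps;$$
\item[(N2)] $|c_u-c_v|\ge100\eps$ and $|A_u(z-c_u)-A_v(z-c_v)|\ge100\eps\Amax$.
\end{enumerate}
One node, the {\em root}, is exempted from (N2).
\end{defin}

We write $\eps_\nu,J_\nu,\dots$ when the node has to be specified. A node produces the words
$$B_k=u^{1-k}v\quad(k\le0),\qquad B_k=uv^{1+k}\quad(k\ge0),$$
for $k$ in the set $\Kc_\nu=\{k\in\Z;\ -N_u\le k\le N_v\}$. At the root, we keep only the indices $k\le0$. We set
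$$d_k=(1+\lambda_u)^{-|k|}\quad(k\le0),\qquad d_k=(1+\lambda_v)^{-k}\quad(k\ge0).$$

\subsection{Elimination of the interior sites}\label{sselim}

Let $B=u^av^b$ be one of the words $B_k$, and let $x,x'\in E$. The {\em model problem} is to find $y_1,\dots,y_{a+b-1}$ such that, with $y_0=x$ and $y_{a+b}=x'$,
\begin{equation}\label{eqmodel}
\begin{aligned}
y_{j-1}-2y_j+y_{j+1}&=\Gamma_u(y_j-c_u)&&(0<j<a),\\
A_u(y_{a-1}-y_a)+A_v(y_{a+1}-y_a)&=\kappa(y_a-z),\\
y_{j-1}-2y_j+y_{j+1}&=\Gamma_v(y_j-c_v)&&(a<j<a+b).
\end{aligned}
\end{equation}
These are the critical point equations of a coercive function with positive definite Hessian. So there is a unique solution, and it depends smoothly on $(x,x')$. By the maximum principle, all the $y_j$ lie in $E$. The middle equation then gives
\begin{equation}\label{eqpin}
|y_a-z|\le2\ell\,\Amax/\kappa\le\eps .
\end{equation}
We define
$$\Phi_B(x,x')=F_u(x)+A_u(y_1-x),\qquad\Psi_B(x,x')=G_v(x')+A_v(y_{a+b-1}-x').$$
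Reversing the order of the sites exchanges $u$ with $v$ and $F$ with $G$, and preserves (N0)--(N2). So we only give the computations for $B=u^av$. We begin with the first line of \eqref{eqmodel}.

\begin{lemma}\label{lemrun}
Let $a\le N_u+1$ and $y_0,y_a\in E$. Let $y_1,\dots,y_{a-1}$ solve the first line of \eqref{eqmodel}, and set $t_j=y_j-c_u$. Then $|t_j|\le\eps$ for $0<j<a$.

Assume moreover that $a\ge2$, $|y_0-m|\le50\eps$ and $|y_a-z|\le2\eps$. Then $t_1$ and $t_{a-1}$ are in the walls of $\Gamma_u$, and the $t_j$ with $1<j<a-1$ are in the core.
\end{lemma}

\begin{proof}
Write $\eta=\eta_u$ and $H(t)=2t+\Gamma_u(t)$, so that $H(t_j)=t_{j-1}+t_{j+1}$. All the $y_j$ are in $E$, hence $|\Gamma_u(t_j)|\le2\ell\le1$. By \eqref{eqGamma},
$$|t_j|\le\eta^2(1+3\eta^2)\le\eps\qquad(0<j<a).$$
Under the additional assumptions, (N1) gives $t_0\le-50\eps$, $t_a\ge98\eps$ and $|t_0+t_a|\ge48\eps$. If $a=2$, then $|H(t_1)|\ge48\eps$. If $a\ge3$, then $H(t_1)\le-49\eps$ and $H(t_{a-1})\ge97\eps$. As $5\eta^2<\eps$, \eqref{eqGamma} shows that $t_1$ and $t_{a-1}$ are in the walls, and that $t_1<0<t_{a-1}$ when $a\ge3$.

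Now let $1<j<a-1$. If $\lambda_u\ge\eta$, then
$$|H(t_j)|\le2\eta^2(1+3\eta^2)\le(2+\lambda_u)\eta^2=H(\eta^2),$$
so $t_j$ is in the core. Otherwise $a-2\le N_u\le1/\eta$. The sequence $\max(t_j,0)$ is convex on $[1,a-1]$ and vanishes at $j=1$. Hence
$$t_j\le\left(1-\tfrac1{a-2}\right)\eta^2(1+3\eta^2)\le\eta^2 .$$
The same argument, from the other end, gives $t_j\ge-\eta^2$.
\end{proof}

For $e_1,\dots,e_{a-1}\ge0$, let $\Delta$ be the determinant of the tridiagonal matrix with diagonal entries $2+e_j$ and off-diagonal entries $-1$. We take $\Delta=1$ if $a=1$. In the expansion of $\Delta$, the coefficient of $\prod_{j\in P}e_j$ is the product of the lengths of the pieces into which $P$ cuts $[0,a]$. So $\Delta$ does not decrease when an entry is increased or when a new entry is inserted. The derivative $\partial\Delta/\partial e_1$ is the determinant obtained by deleting $e_1$. Hence adding $M\ge0$ to $e_1$, or to $e_{a-1}$, multiplies $\Delta$ by at most $1+M$.

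Let $\Delta^0_a$ be the value of $\Delta$ when all the $e_j$ equal $\lambda_u$. The recurrence $\Delta^0_{a+1}=(2+\lambda_u)\Delta^0_a-\Delta^0_{a-1}$, with $\Delta^0_0=0$, gives
\begin{equation}\label{eqDelta}
1+\lambda_u\le\Delta^0_{a+1}/\Delta^0_a\le3 .
\end{equation}
We set $H_a=A_u/\Delta^0_a$.

In the problem of Lemma \ref{lemrun}, we have $\partial y_1/\partial y_a=\partial y_{a-1}/\partial y_0=1/\Delta$, with $e_j=\Gamma_u'(t_j)$. We always have $\Delta\ge\Delta^0_a$. When $|y_0-m|\le50\eps$ and $|y_a-z|\le2\eps$, the $e_j$ do not depend on $(y_0,y_a)$, and
\begin{equation}\label{eqDelta2}
\Delta\le(1+\eta_u^{-4})^2\Delta_a^0\le2\eps^{-8}\Delta^0_a .
\end{equation}

Differentiating the whole system \eqref{eqmodel} for $B=u^av$, we obtain
\begin{equation}\label{eqcoupling}
\frac{\partial\Phi_B}{\partial x'}=\frac{\partial\Psi_B}{\partial x}=\frac{A_uA_v}{\Delta\,\kappa'},\qquad
\kappa'=\kappa+A_v+A_u\left(1-\frac{\partial y_{a-1}}{\partial y_a}\right).
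\end{equation}
Here $\partial y_{a-1}/\partial y_a\in[0,1]$ is taken in the problem of Lemma \ref{lemrun}, so $\kappa\le\kappa'\le2\kappa$. For all $x,x'\in E$, the quantity \eqref{eqcoupling} is therefore positive and at most $\eps^{10}\Amin/\Delta^0_a\le\eps^{10}H_a$.

By \eqref{eqpin} and Lemma \ref{lemrun}, the linearization of \eqref{eqmodel} has constant coefficients for $|x-m|\le50\eps$. So $\Phi_B$ and $\Psi_B$ are affine there. For each $B=B_k$, we can thus define a number $A_B$ and two affine functions $F_B,G_B$ by
\begin{equation}\label{eqnew}
\Phi_B(x,x')=F_B(x)+A_B(x'-x),\qquad\Psi_B(x,x')=G_B(x')+A_B(x-x')
\end{equation}
for $x,x'\in J$. From \eqref{eqDelta}--\eqref{eqcoupling} we get
\begin{equation}\label{eqA}
\eps^{19}\,3^{-|k|}\,\Amin\ \le\ A_{B_k}\ \le\ \eps^{10}\,d_k\,\Amin .
\end{equation}
The maximum principle for the linearized equations gives $0\le\partial_xy_j+\partial_{x'}y_j\le1$. Hence
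\begin{equation}\label{eqslopes}
|F_B'|\le|F_u'|+A_u,\qquad|G_B'|\le|G'_v|+A_v .
\end{equation}

\subsection{Separation of the forces}

\begin{defin}
A {\em type} is a pair $\tau=(k,l)$ of elements of $\Kc_\nu$ with $|k-l|\le1$. It stands for $B_k$ followed by $B_l$. We set
$$L_\tau=G_{B_k}+F_{B_l},\qquad h_\tau=3\eps(A_{B_k}+A_{B_l}),\qquad L_\tau^\pm=L_\tau\pm h_\tau .$$
The {\em band} of $\tau$ is the closed region over $J$ between the graphs of $L^-_\tau$ and $L^+_\tau$. The {\em floor} and the {\em ceiling} of $\nu$ are
$$L_\nu^\pm=G_v+F_u\pm3\ell(A_u+A_v).$$
\end{defin}

\begin{prop}\label{propbands}
The bands are pairwise disjoint and lie between the floor and the ceiling. Order the types by the height of their bands. Then:
\begin{enumerate}
\item $(k+1,k)$ is below both $(k,k)$ and $(k+1,k+1)$, and $(k,k+1)$ is above both;
\item read from the top, the types form a group of at most three, followed by at most two sequences, finite or infinite, one entirely above the other;
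\item for $\tau=(k,l)$, let $L_\tau^\sharp$ be the pointwise infimum on $J$ of the ceiling and of the $L^-_{\tau'}$ with $\tau'>\tau$. Then $L^\sharp_\tau$ is affine, and $L_\tau^\sharp-L^-_\tau\le C\Amax\,d_k$ on $J$.
\end{enumerate}
\end{prop}

\begin{proof}
All inequalities between functions are on $J$. Since all the $y_j$ lie in $E$, we have $|L_\tau-G_v-F_u|\le\ell(A_u+A_v)$. With \eqref{eqA}, this puts the bands between the floor and the ceiling.

In this proof, an index $a$ on $A,F,G,\Psi$ refers to the word $u^av$. In the setting of Lemma \ref{lemrun}, the list $(e_j)$ for $a+1$ is obtained from the list for $a$ by inserting one entry. So \eqref{eqcoupling} gives
\begin{equation}\label{eqAa}
A_{a+1}\le2A_a .
\end{equation}

{\em Comparison of two successive words.} Let $x\in J$, and let $(y_j)$ solve the model problem for $u^{a+1}v$ with both ends at $x$. Removing the first site leaves a solution for $u^av$, so
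$$G_{a+1}(x)-G_a(x)=\int_x^{y_1}\partial_1\Psi_a(t,x)\,dt .$$
We have $y_1\ge c_u-\eps\ge m+99\eps$. The integrand is positive, is at most $\eps^{10}H_a$, and equals $A_a$ for $|t-m|\le50\eps$. Hence
\begin{equation}\label{eqG}
49\eps A_a\le G_{a+1}-G_a\le\eps^{10}H_a .
\end{equation}
Let $Y(x,y)$ be the value of $y_1$ in the problem of Lemma \ref{lemrun} of length $a$ with ends $x,y$. Then $F_a(x)-F_{a+1}(x)=A_u(Y(x,y)-Y(x,y'))$, where $y$ and $y'$ are the values of $y_a$ for the words $u^av$ and $u^{a+1}v$. We have $y\ge z-\eps$ and $y'\le c_u+\eps\le z-99\eps$. The function $A_u\partial_yY$ is positive and at most $H_a$. By \eqref{eqDelta2}, it is at least $\frac12\eps^8H_a$ on $[z-2\eps,z-\eps]$. Hence
\begin{equation}\label{eqF}
\tfrac12\eps^9H_a\le F_a-F_{a+1}\le H_a .
\end{equation}
Together with the symmetric estimates, this shows that $F_{B_k}$ increases and $G_{B_k}$ decreases with $k$. This gives assertion 1, once the bands are known to be disjoint.

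{\em The $u$-branch.} For $a\ge2$, call {\em cluster $a$} the set of types whose second word is $u^av$. Their first word is $u^{a'}v$ with $|a'-a|\le1$. The {\em $u$-branch} is the union of these clusters, and the {\em $v$-branch} is defined symmetrically.

Take two types of cluster $a$, with first words $u^{a'}v$ and $u^{a'+1}v$. By \eqref{eqG}, their lines are at least $49\eps A_{a'}$ apart. By \eqref{eqAa}, their half-widths add up to at most $21\eps A_{a'}$. So the bands of a cluster are disjoint. They lie within $2\eps^{10}H_{a-1}$ of $G_a+F_a$. On the other hand, \eqref{eqG}, \eqref{eqF} and $H_{a-1}\le3H_a$ give
$$(G_a+F_a)-(G_{a+1}+F_{a+1})\ge(\tfrac12\eps^9-\eps^{10})H_a>2\eps^{10}(H_{a-1}+H_a).$$
So cluster $a+1$ lies below cluster $a$.

{\em The central group.} The remaining types are $(0,0)$, $(-1,0)$ and $(0,1)$. Let $T=L_{(0,0)}$. The model problem for $uv$ is linear, so $\partial_1\Psi_1=A_1$ on $E\times E$. Hence
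$$|L_{(-1,0)}(x)-T(x)-A_1(c_u-x)|\le\eps A_1,$$
and the same holds for $L_{(0,1)}$ with $c_v$ in place of $c_u$. By (N1) and (N2), the three lines are at least $98\eps A_1$ apart, while the half-widths are at most $9\eps A_1$. So the three bands are disjoint. By \eqref{eqA}, they lie within $\eps\Amin$ of $T$.

{\em Position of the branches.} The value of $y_1$ is within $\eps$ of $z$ for the word $uv$, and within $\eps$ of $c_u$ for $u^av$ with $a\ge2$. So $|F_a-F_1+A_u(z-c_u)|\le2\eps A_u$ for $a\ge2$. Moreover, $G_{a'}(x)=\Psi_1(y,x)$ for some $y\in E$, so $|G_{a'}-G_1|\le A_1\le\eps^{10}A_u$ for all $a'$. Thus the bands of the $u$-branch lie within $3\eps A_u$ of $T-A_u(z-c_u)$. Symmetrically, those of the $v$-branch lie within $3\eps A_v$ of $T-A_v(z-c_v)$. By (N1), both branches are below the central group. By (N2), one branch is entirely above the other. At the root there is no $v$-branch and no type $(0,1)$, and (N2) is not needed. We have proved disjointness and assertions 1 and 2.

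By assertion 2, $L^\sharp_\tau$ is the ceiling, the lower edge of a band, or the limit of an infinite branch. It is therefore affine. If $\tau$ is in a cluster $a\ge3$ of the $u$-branch, the next band above it is in cluster $a$ or $a-1$. Then \eqref{eqF} and \eqref{eqDelta} give $L^\sharp_\tau-L_\tau^-\le CH_{a-2}\le CA_ud_k$. The $v$-branch is symmetric. All the other types have $|k|\le2$, and for them $L_\tau^\sharp-L_\tau^-\le L_\nu^+-L_\nu^-\le\Amax$ is enough.
\end{proof}

\section{Construction of the map}\label{s3}

\subsection{The children of a node}\label{sschildren}

Let $\nu$ be a node. For $\tau=(k,l)$, set $\wt\tau=\max(\wt k,\wt l)$. We have $\sum_\tau\wt\tau^{-2}<5$. So we can place in the middle half of $J$ closed intervals $\Sigma_\tau$ of length $\eps/(10\wt\tau^2)$, with disjoint interiors and in the same order as the types.

We make $B_k$ into a block by using $A_{B_k},F_{B_k},G_{B_k}$ from \eqref{eqnew}, and by setting
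$$\eta_{B_k}=\delta\eps\wt k^{-4},\qquad c_{B_k}=\text{the center of }\Sigma_{(k,k)} .$$
Since $|B_k|\le\wt k\max(|u|,|v|)\le\wt k/\eps$, we do have $\eta_{B_k}\le\delta/|B_k|$.

For $k,k+1\in\Kc_\nu$, we define the {\em child} $\nu_k=(B_k,B_{k+1})$. Its interval $E$ is the interval $J$ of $\nu$, and its point $m$ is the center of $\Sigma_{(k+1,k)}$. Its point $z$ is given by the next lemma.

\begin{lemma}\label{lemchild}
The point $z$ can be chosen in the middle fifth of $\Sigma_{(k,k+1)}$ so that $\nu_k$ is a node.
\end{lemma}

\begin{proof}
Primes refer to the data of $\nu_k=(u',v')$. Let $n=\wt{(k,k+1)}$ and $\sigma=\eps/(10n^2)$, so that $\eps'=\delta\eps n^{-4}=10\delta\sigma/n^2$. Condition (N0) is clear, because $(3/2)^4<6$.

The four points $m',c_{u'},c_{v'},z'$ lie in the middle fifths of four different intervals of length at least $\sigma$. So they are at distance at least $\frac45\sigma>100\eps'$ from each other, and at least $\frac25\sigma>100\eps'$ from the ends of $J$. They are correctly ordered by Proposition \ref{propbands}.

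The conditions $|m'+z'-2c_w|\ge100\eps'$ exclude two intervals of length $200\eps'$ for $z'$. For the last condition, assume for instance that $\Amax'=A_{v'}$, and write
$$A_{u'}(z'-c_{u'})-A_{v'}(z'-c_{v'})=A_{v'}(c_{v'}-c_{u'})+(A_{u'}-A_{v'})(z'-c_{u'}).$$
If $|A_{u'}-A_{v'}|\le\Amax'/(40n^2)$, the absolute value of this expression is at least $\Amax'(\frac45\sigma-\frac14\sigma)\ge100\eps'\Amax'$ for every $z'$. Otherwise, the condition excludes an interval of length at most $8000n^2\eps'=80000\,\delta\sigma$. The total excluded length is less than $\sigma/5$.
\end{proof}

\subsection{The staircase}\label{ssstair}

For each type $\tau$ of $\nu$, we define $Z_\tau=h_\tau\Theta(Y_\tau/h_\tau)$, where
$$Y_\tau(x)=\begin{cases}
A_{B_k}\,\Gamma_{B_k}(x-c_{B_k})&\text{if }\tau=(k,k),\\
\kappa_{\nu_k}(x-z_{\nu_k})&\text{if }\tau=(k,k+1),\\
4h_\tau(x-m_{\nu_k})/\eps_{\nu_k}&\text{if }\tau=(k+1,k).
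\end{cases}$$
The function $Z_\tau$ is non-decreasing. It goes from $-h_\tau$ to $h_\tau$ within the middle three fifths of $\Sigma_\tau$. Let $\chi_\tau$ be a rescaled copy of $\chi$ that rises in the last fifth of $\Sigma_\tau$, and let $\chi_*$ be one that rises in the second eighth of $J$. The function $L_*=\inf_\tau L_\tau^-$ is affine. On $J$, we set
$$\psi_\tau=Z_\tau+h_\tau+\chi_\tau\cdot(L_\tau^\sharp-L^+_\tau),\qquad
\varphi_\nu=L_\nu^-+\chi_*\cdot(L_*-L_\nu^-)+\sum_\tau\psi_\tau .$$
The function $\psi_\tau$ vanishes on the left of $\Sigma_\tau$, equals $L^\sharp_\tau-L_\tau^-$ on its right, and lies between these two values on $\Sigma_\tau$. By Proposition \ref{propbands}, the sum telescopes, and we get:
\begin{enumerate}
\item[(S1)] $L_\nu^-\le\varphi_\nu\le L_\nu^+$, with $\varphi_\nu=L_\nu^-$ near the left end of $J$ and $\varphi_\nu=L_\nu^+$ near the right end;
\item[(S2)] $\varphi_\nu\le L_\tau^-$ on the left of $\Sigma_\tau$, and $\varphi_\nu\ge L_\tau^+$ on its right;
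\item[(S3)] $\varphi_\nu=L_\tau+Z_\tau$ on the first four fifths of $\Sigma_\tau$, and $\varphi_\nu\ge L^+_\tau$ on the last fifth.
\end{enumerate}
The edges of the band of $(k+1,k)$ are the floor and the ceiling of $\nu_k$. So, on $J_{\nu_k}$, the function $\varphi_\nu$ lies between this floor and this ceiling, and it agrees with $\varphi_{\nu_k}$ near the two ends.

We create the root by the same procedure, with $J$ replaced by $I=[-\frac1{40},\frac1{40}]$, $\eps$ by $\frac1{20}$, and the floor and the ceiling by $-2$ and $2$. The blocks are the two letters $w\in\{0,1\}$, with
$$A_w=1,\qquad F_w=w,\qquad G_w=-w,\qquad\eta_w=\delta/320 .$$
There are three types $(1,0)<(0,0)<(0,1)$, all given the weight $\wt\tau=2$. Their lines are $-1,0,1$ and their half-widths are $\frac3{10}$. We set $c_1=c_0$, so that the pair $(1,1)$ has the same line and the same function $Y$ as $(0,0)$. The proof of Lemma \ref{lemchild} gives a point $z$ for which (N1) holds. We obtain the root $(0,1)$, with $E=I$, and a smooth function $\varphi^0$ on $I$.

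The root and its blocks have {\em depth} $0$, and the depth increases by $1$ from a node to its children. At depth $n$ we have
$$\eps_\nu\le\delta^{n+1},\qquad|w|\ge2^n,\qquad A_w\le2^{-n}.$$
The intervals $J_\nu$ of a given depth are disjoint, and $\sum_\nu\eps_\nu<\infty$. We define $\varphi^{n+1}$ from $\varphi^n$ by replacing it with $\varphi_\nu$ on each $J_\nu$ of depth $n$.

\subsection{Smoothness}

For every $s\ge1$ and every node, we have
\begin{equation}\label{eqsum}
\sum_{k\in\Kc_\nu}\wt k^sd_k\le C_s(\omega_u^{s+1}+\omega_v^{s+1})\le C_s\max(|u|,|v|)\le C_s/\eps .
\end{equation}
This is where the hypothesis $\log\omega_q=o(\log q)$ enters.

\begin{lemma}\label{lemflat}
For every $s\ge1$, all the blocks satisfy $A_w\le C_s\eta_w^s$.
\end{lemma}

\begin{proof}
Let $M_n$ be the supremum of $A_w/\eta_w^s$ over the blocks of depth $n$. For a node of depth $n$, one of $\eta_u,\eta_v$ equals $\eps$, so $\Amin\le M_n\eps^s$. By \eqref{eqA} and \eqref{eqsum},
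$$A_{B_k}/\eta_{B_k}^s\le M_n\,\eps^{10}\,\delta^{-s}\wt k^{4s}d_k\le C_s\eps^9M_n .$$
Hence $M_{n+1}\le C_s\delta^{n+1}M_n$, and the sequence $(M_n)$ is bounded.
\end{proof}

\begin{prop}\label{propsmooth}
The sequence $(\varphi^n)$ converges in $C^\infty(I)$.
\end{prop}

\begin{proof}
Fix $s\ge1$, a node $\nu$ of depth $n$ and a type $\tau=(k,l)$. The derivatives of order $1$ to $s$ of $\chi_\tau$ and of $Y_\tau/h_\tau$ are bounded by $C_s$ times a power of $\wt k/\eps$, with an exponent that depends only on $s$. Both $h_\tau$ and the affine function $L^\sharp_\tau-L_\tau^+$ are bounded by $C\Amax d_k$ on $J$. The slope of this affine function is therefore at most $C\Amax d_k/\eps$. So there is an integer $s'$, depending only on $s$, such that
$$\|\psi_\tau\|_{C^s(J)}\le C_s\,\Amax\,d_k\,(\wt k/\eps)^{s'} .$$
By \eqref{eqsum}, the series that defines $\varphi_\nu$ converges in $C^s(J)$. The functions $\chi_*\cdot(L_*-L_\nu^-)$ and $\varphi^n-L_\nu^-$ have $C^s(J)$ norms at most $C_s\Amax\eps^{-s-1}$. Taking $s'\ge s$, and using Lemma \ref{lemflat} and (N0), we get
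$$\|\varphi_\nu-\varphi^n\|_{C^s(J)}\le C_s\,\Amax\,\eps^{-s'-1}\le C_s\,\eps .$$
This difference vanishes near the ends of $J$, so it extends smoothly by $0$. Since $\sum_\nu\eps_\nu<\infty$, the sum of these differences over all the nodes converges in $C^s(I)$.
\end{proof}

Let $\varphi$ be the limit. It equals $-2$ near the left end of $I$ and $2$ near the right end. We extend it smoothly to $\T$, letting it drop once from $2$ to $-2$ outside $I$, so steeply that
\begin{equation}\label{eqbarrier}
x\in\T\setminus I\ \text{ and }\ |\varphi(x)|\le1\quad\Longrightarrow\quad\varphi'(x)<-2 .
\end{equation}
We choose the position of the drop so that $\int_\T\varphi=0$. From now on, $f=f_\varphi$. By Mather's criterion, $f$ has no essential invariant curve.

The only other property of $\varphi$ that we need is the following.

\begin{lemma}\label{lemloc}
Let $\nu=(u,v)$ be a node, let $w,w'\in\{u,v\}$, and let $x\in E$ satisfy
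$$|\varphi(x)-G_w(x)-F_{w'}(x)|\le\ell(A_w+A_{w'}).$$
\begin{enumerate}
\item If $w=w'$, then $\varphi=G_w+F_w+A_w\Gamma_w(\cdot-c_w)$ near $x$.
\item If $(w,w')=(u,v)$, then $\varphi=G_u+F_v+\kappa\,(\cdot-z)$ near $x$.
\item If $(w,w')=(v,u)$, then $x\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(w,w')$ is a type $\tau$ of the parent of $\nu$ (or of the initial step, if $\nu$ is the root). The assumption reads $|\varphi(x)-L_\tau(x)|\le h_\tau/3$.

After the step of the parent, the function is only modified on the intervals $J$ of the children. On each of them, by (S1), it stays in the band of the corresponding type. So (S2) holds for $\varphi$, and (S3) holds for $\varphi$ outside these intervals. Hence $x\in\Sigma_\tau$.

In case 3, we have $|\varphi-L_\tau|\ge h_\tau$ on $\Sigma_\tau\setminus J$, so $x\in J$. In cases 1 and 2, (S3) gives $|Z_\tau(x)|\le h_\tau/3$. Then $\varphi=L_\tau+Z_\tau=L_\tau+Y_\tau$ near $x$.
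\end{proof}

\section{On the minimizing orbits of the map}\label{s4}

\subsection{Coding}

Let $(\theta_j)$ be an orbit as in (AM2), with rotation number $\rho\in[0,\frac12]$. Then $0\le\theta_{j+1}-\theta_j<1$, so $|\varphi(\theta_j)|<1$ by \eqref{eqorbit}. We also have $\varphi'(\theta_j)\ge-2$. By \eqref{eqbarrier}, we can write
$$\theta_j=n_j+x_j,\qquad n_j\in\Z,\quad x_j\in I .$$
The {\em word} of the orbit is the sequence $(n_{j+1}-n_j)_{j\in\Z}$.

\begin{defin}
A sequence in two letters $u,v$ is {\em mechanical with frequency $\gamma\in[0,1]$} if its $j$-th letter is $v$ exactly when $n_{j+1}-n_j=1$, where, for some $\beta$, either $n_j=\lfloor j\gamma+\beta\rfloor$ for all $j$ or $n_j=\lceil j\gamma+\beta\rceil$ for all $j$.
\end{defin}

By (AM2), the map $j\rho+p\mapsto n_j+p$ is non-decreasing, takes integer values and commutes with the translation by $1$. So the word of the orbit is mechanical with frequency $\rho$, in the letters $0,1$.

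A mechanical sequence in $u,v$ with frequency $\gamma\in(0,1)$ is a concatenation of two successive words $B_k,B_{k+1}$, and it is again mechanical in these two words. Indeed, if $\gamma\le\frac12$, the positions of the letter $v$ are the integers $\lceil(i-\beta)/\gamma\rceil-1$, or the integers $\lfloor(i-\beta)/\gamma\rfloor$, for $i\in\Z$. The distances between them form a mechanical sequence in $\lfloor1/\gamma\rfloor$ and $\lfloor1/\gamma\rfloor+1$. If $\gamma\ge\frac12$, we argue in the same way with the positions of $u$. In both cases, the sequence is cut exactly at the places where $v$ is followed by $u$.

For every node, $[\slope(u),\slope(v)]$ is a Farey interval with denominators $|u|,|v|$. This holds at the root and passes to the children. The slopes $\slope(B_k)$ increase with $k$. In the regrouping above, $k$ is such that $\slope(B_k)\le\rho\le\slope(B_{k+1})$. If $\rho$ is the slope of one of these two words, then only that word appears.

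\begin{lemma}\label{lempath}
Let $\rho\in\Dc\cap(0,\frac12)$. There is an infinite sequence of nodes, starting at the root and each a child of the previous one, whose Farey intervals contain $\rho$. Every end of a Farey interval that contains $\rho$ is an integer, or the slope of a block $B_k$, $k\in\Kc_\nu$, produced by one of these nodes.
\end{lemma}

\begin{proof}
Suppose that $\rho$ is in the interval of $\nu$, between $\slope(B_k)$ and $\slope(B_{k+1})$. If $k<0$, then
$$\frac1{N_u|u|^2}\le\rho-\slope(u)<\slope(B_{k+1})-\slope(u)=\frac1{|u|\,|B_{k+1}|}<\frac1{|k|\,|u|^2},$$
so $|k|<N_u$. If $k\ge0$, we get $k+1<N_v$ in the same way. At the root, $k<0$ because $\rho<\frac12$. Thus $\nu_k$ is a child of $\nu$.

The Farey intervals that contain $\rho$ are obtained from $[0,1]$ by cutting successively at the mediant. The mediants used between the interval of $\nu$ and that of $\nu_k$ are the slopes of $B_0,B_{\pm1},\dots$, up to the ends of the latter interval.
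\end{proof}

\subsection{Reduction of an orbit}

\begin{defin}
An orbit is {\em reduced at $\nu=(u,v)$} if its word is written as a concatenation of $u$ and $v$ in such a way that:
\begin{enumerate}
\item at every {\em junction} $i$ between two blocks, $x_i\in E$;
\item every block $w$, between two junctions $i<i'$, satisfies \eqref{eqspring} with $x=x_i$ and $x'=x_{i'}$;
\item every Jacobi field satisfies the linearization of these relations:
\begin{equation}\label{eqlin}
\begin{aligned}
\xi_{i+1}-\xi_i&=F_w'\xi_i+A_w(\xi_{i'}-\xi_i),\\
\xi_{i'-1}-\xi_{i'}&=G'_w\xi_{i'}+A_w(\xi_i-\xi_{i'}).
\end{aligned}
\end{equation}
\end{enumerate}
\end{defin}

The orbits of the previous subsection are reduced at the root, by the choice of the data of the two letters.

Let an orbit be reduced at $\nu$. Let $x$ be the position of a junction between two blocks $w$ and $w'$, and let $x_-,x_+$ be the positions of the two neighbouring junctions. Equation \eqref{eqorbit} at this junction becomes
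\begin{equation}\label{eqjunction}
\varphi(x)=G_w(x)+F_{w'}(x)+A_w(x_--x)+A_{w'}(x_+-x).
\end{equation}
The three positions are in $E$, so Lemma \ref{lemloc} applies to $x$. By \eqref{eqlin}, the Jacobi fields satisfy the linearization of \eqref{eqjunction}.

\begin{prop}\label{propreduce}
Suppose that an orbit is reduced at $\nu$, and that its blocks regroup into the two blocks of a child $\nu_k$. Then the orbit is reduced at $\nu_k$.
\end{prop}

\begin{proof}
The new junctions are the old junctions of the form $(v,u)$. By Lemma \ref{lemloc}, their positions lie in $J$, which is the interval $E$ of $\nu_k$.

Consider the old junctions inside a new block $B$. We insert in \eqref{eqjunction} the expressions of $\varphi$ given by Lemma \ref{lemloc}, and obtain exactly the model problem \eqref{eqmodel}. By uniqueness, their positions form its solution. So the left-hand sides of \eqref{eqspring} for $B$ are $\Phi_B(x,x')$ and $\Psi_B(x,x')$, and \eqref{eqnew} gives \eqref{eqspring}.

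The expressions of $\varphi$ hold in a neighbourhood of each of these positions. So the values of a Jacobi field at the old junctions solve the linearized model problem. The unique solution of this problem is the derivative of the solution of \eqref{eqmodel} with respect to the ends. This gives \eqref{eqlin} for $B$.
\end{proof}

\subsection{Proof of the Key Lemma}

We already know that $f$ is $C^\infty$ and has no essential invariant curve. By the symmetries of subsection \ref{ssAM}, we may assume that $\rho\in\Dc\cap(0,\frac12)$. These symmetries preserve Farey intervals, and a convergent of $\rho$ is an end of a Farey interval that contains $\rho$. It is therefore enough to prove (b) for all such ends $p/q$.

\medskip
\noindent{\em Residues.} Consider a minimizing periodic orbit with rotation number $p/q$. If $p/q$ is an integer, we may assume that it is $0$. The word of the orbit is then the constant word $0$, and the orbit is reduced at the root. Otherwise, by Lemma \ref{lempath}, $p/q$ is the slope of a block produced by a node $\nu$. It is interior to the Farey interval of $\nu$, hence to those of all the ancestors of $\nu$. By repeated use of Proposition \ref{propreduce}, the orbit is reduced at a child of $\nu$ that contains this block.

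In both cases, the word of the orbit is the repetition of a single block $w$ of length $q$. By periodicity, all the junctions have the same position $x$. Then \eqref{eqjunction} and Lemma \ref{lemloc} give $\Gamma_w(x-c_w)=0$, which implies $\Gamma'_w(x-c_w)=\lambda_q$. So every Jacobi field satisfies, at the junctions $i$,
$$\xi_{i-q}-2\xi_i+\xi_{i+q}=\lambda_q\,\xi_i .$$
By \eqref{eqlin}, the values $(\xi_i,\xi_{i+q})$ determine the field, so they are linear coordinates on the tangent plane. In these coordinates, $Df^q$ is a companion matrix with trace $2+\lambda_q$. The residue is thus $-\lambda_q/4$.

If $\lambda_q>0$, then $x=c_w$, and \eqref{eqspring} determines the orbit. This proves (b).

\medskip
\noindent{\em Lyapunov exponents.} By \eqref{eqslopes}, all the slopes $|F'_w|$ and $|G'_w|$ are at most $2$. So \eqref{eqlin} shows that, along a block $w$ of a reduced orbit,
\begin{equation}\label{eqnorm}
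\|Df^{|w|}\|\le C/A_w .
\end{equation}
Let $\alpha_n$ and $\gamma_n$ be the suprema of $\frac1{|w|}\log\frac1{\eta_w}$ and of $\frac1{|w|}\log\frac1{A_w}$ over the blocks of depth $n$. If $B=B_k$ is produced by a node of depth $n$, then (N0) and $|u|,|v|\ge2^n$ give
$$\max(|u|,|v|)\le\tfrac23|B|,\qquad\wt k\le2^{-n}|B| .$$
The definition of $\eta_B$ and the lower bound in \eqref{eqA} now give
$$\alpha_{n+1}\le\tfrac23\alpha_n+C2^{-n},\qquad\gamma_{n+1}\le\tfrac23\gamma_n+19\alpha_n+C2^{-n}.$$
Hence $\alpha_n\to0$ and $\gamma_n\to0$.

By Lemma \ref{lempath} and Proposition \ref{propreduce}, the orbit of any $x\in K_\rho$ is reduced at a node of each depth $n$. Applying \eqref{eqnorm} to its successive blocks, we get
$$\limsup_{j\to+\infty}\frac1j\log\|Df^j(x)\|\le\gamma_n+C2^{-n}\qquad\text{for all }n .$$
As $f$ preserves area, both exponents of $\mu_\rho$ are zero. This proves (a). \qed

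\section{About Greene's criterion}\label{s5}

\subsection{Proof of Theorems \ref{thall} and \ref{thzero}}

For Theorem \ref{thall}, we apply the Key Lemma with $N_q=\infty$. Then $\omega_q=1/\lambda_q$, the set $\Dc$ contains all the irrational numbers, and every rational number is a convergent of one of them.

For Theorem \ref{thzero}, we apply it with $\lambda_q=0$, so that $\omega_q=N_q$.

\subsection{Proof of Corollary \ref{cor}}

The first assertion follows from the vanishing of the exponents of $\mu_\rho$.

The second one is an application of \cite[Theorem 4 of the arXiv version]{AB}. That theorem gives exactly this conclusion for every compact invariant set of a $C^1$ diffeomorphism which is uniquely ergodic and has zero Lyapunov exponents.

For the third one, recall that a minimax orbit with rotation number $p/q$ lies between the minimizing periodic orbit $(\theta_j)$ and its next translate $(\theta_j^+)$, see \cite{MF}. By (AM2), we have $\sum_{j=1}^q(\theta_j^+-\theta_j)=1$. So the average distance between the minimax orbit and the minimizing orbit is $O(1/q)$. By (AM1), the invariant probabilities on the minimax orbits converge to $\mu_\rho$ when $p_n/q_n\to\rho$.

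The largest Lyapunov exponent of an invariant probability $\mu$ is $\inf_j\frac1j\int\log\|Df^j\|\,d\mu$, which is upper semi-continuous in $\mu$. So the largest exponents $\Lambda_n\ge0$ of the minimax orbits tend to $0$. Since $|R_n|\le e^{q_n\Lambda_n}$, we conclude that $\limsup\Rc_n\le1$.

\end{document}
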